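\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,scale={0.74,0.76},marginratio={1:1}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\err}{\mathsf{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Metastability beyond the reconstruction threshold]
{Metastability for Glauber dynamics on random regular graphs beyond the reconstruction threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

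\begin{abstract}
We consider Glauber dynamics for the Ising ferromagnet on a random $d$-regular graph, at fixed
temperature and magnetic field, as the number of vertices tends to infinity. For large fixed $d$ we
determine the exponential growth rate of the crossover time from all spins down to all spins up, and
of the mixing time, for couplings up to order $\log d/\sqrt d$. This range extends past the
reconstruction threshold, where annealed computations cease to be correct. The rate is the barrier in
the quenched free energy as a function of the magnetisation. In zero field it equals the free energy
of the ferromagnet minus the free energy of the $\pm J$ \emph{spin glass} on the same graph.

To identify the rate we prove that, for couplings up to order $d^{-1/3}$, the ferromagnet at zero
magnetisation has the same free energy as the spin glass and the antiferromagnet. This is the
free-energy form of the Zdeborov\'a--Boettcher conjecture at positive temperature, which was known up
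to the reconstruction threshold. The key step is a cavity estimate showing that the multi-overlaps that
obstruct the interpolation method for ferromagnets are controlled by the one that does not.
\end{abstract}

\maketitle

\section{Introduction and main theorems}

A ferromagnet whose spins oppose a weak magnetic field can wait a long time before it reverses.
Reversal needs a rare fluctuation, the \emph{critical droplet}. The cost of this fluctuation is the
exponent in the Arrhenius law for the crossover time, and finding it is the first task in the theory of
metastability. The monographs \cite{OV,BdH} describe how this is done for lattice and mean-field models.

On a sparse random graph the critical droplet contains a positive fraction of the $n$ vertices, and its
shape solves a random optimisation problem. Dommers \cite{D} and Dommers, den Hollander, Jovanovski and
Nardi \cite{DHJN} studied the Configuration Model in the limit of zero temperature. They bounded the
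exponent above and below by multiples of $n$, and left the exact constant open. At fixed temperature the
exponent is known for dense Erd\H{o}s--R\'enyi graphs \cite{dHJ,BMP}, and for an annealed dynamics on
random regular graphs \cite{CHK}. For the quenched dynamics on random regular graphs, Can, van der
Hofstad and Kumagai \cite{CHK} proved exponential lower bounds.

Here we find the exact quenched exponent on random regular graphs of large fixed degree, in a range of
temperatures that includes a regime where the critical droplet has the free energy of a spin glass.
Sections~\ref{s:model} and~\ref{s:profile} contain the definitions, Section~\ref{s:main} the results,
and Section~\ref{s:disc} a comparison with earlier work.

\subsection{Ising model and Glauber dynamics}\label{s:model}

Let $G_n=(V,E)$ be the Configuration Model on $n$ vertices with all degrees equal to $d\ge3$. (If $dn$ is
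odd, one half-edge stays unmatched. This is only used in Section~\ref{s:proofs}.) Expectation over the
graph is denoted by $\EE$. As in \cite{DHJN}, for $J>0$, $h\ge0$ and $\sigma\in\{-1,+1\}^V$, put
\[
\cH(\sigma)=-\frac J2\sum_{(u,v)\in E}\sigma_u\sigma_v-\frac h2S(\sigma),\qquad
S(\sigma)=\sum_{v\in V}\sigma_v,
\]
and let $\mu=e^{-\beta\cH}/Z$ be the Gibbs measure. The dynamics runs in continuous time, and jumps from
$\sigma$ to a configuration $\sigma'\sim\sigma$ differing in one spin at rate
$e^{-\beta[\cH(\sigma')-\cH(\sigma)]_+}$. We write $P_\sigma,E_\sigma$ for its law and expectation,
$\tau$ for hitting times, $t_{\rm mix}$ for the total variation mixing time, and $\boxminus,\boxplus$ for
the two constant configurations. The relevant parameters are
\[
K=\tfrac12\beta J,\qquad \theta=\tanh K,\qquad \eta=\frac h{Jd}.
\]
The phase transition occurs at $(d-1)\theta=1$. The \emph{reconstruction threshold} is
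$(d-1)\theta^2=1$.

\subsection{The free energy profile}\label{s:profile}

Give the edges i.i.d.\ signs $j_{uv}\in\{-1,+1\}$ with mean $t\in[-1,1]$. The cases $t=1,0,-1$ are the
ferromagnet, the spin glass and the antiferromagnet. For $m\in[-1,1]$, let $Z(m)$ be the sum of
$\exp(K\sum_{E}j_{uv}\sigma_u\sigma_v)$ over the configurations with $\lfloor n(1+m)/2\rfloor$ up-spins,
and let $Z_{\rm all}$ be the sum over all configurations. Define
\[
f_{n,t}(m)=\tfrac1n\EE\log Z(m),\qquad \phi_{n,t}=\tfrac1n\EE\log Z_{\rm all},\qquad
I_\epsilon=[-1+\epsilon,1-\epsilon].
\]
By Dembo and Montanari \cite{DM}, $\phi_{n,1}$ converges to
\[
\phi_{\rm F}=\tfrac d2\log\cosh K-\tfrac d2\log(1+\theta x^2)+\log\big[(1+\theta x)^d+(1-\theta x)^d\big],
\]
where $x$ is the largest solution of $x=\tanh((d-1)\artanh(\theta x))$.

\subsection{Main theorems}\label{s:main}

The first theorem says that the profile of the ferromagnet has a limit, and that the limit has no convex
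corners.

\begin{theorem}\label{t:profile}
There is a universal $c>0$ such that the following holds if $d^2\theta^5\le c$. The functions $f_{n,1}$
converge uniformly on $[-1,1]$ to an even continuous function $f$. For each $\epsilon>0$ there is
$C_*<\infty$ such that
\begin{equation}\label{semiconcave}
f(m+\delta)+f(m-\delta)\le2f(m)+C_*\delta^2\qquad\text{whenever } m\pm\delta\in I_\epsilon.
\end{equation}
\end{theorem}

The second theorem is the Arrhenius law. Its hypotheses imply that of Theorem~\ref{t:profile}.

\begin{theorem}\label{t:cross}
For every $\eta_0\in[0,1)$ there are $c_0,C_0,d_0\in(0,\infty)$ with the following property. Let
\[
d\ge d_0,\qquad 0\le\eta\le\eta_0,\qquad \frac{C_0}d\le K\le\frac{c_0\log d}{\sqrt d}.
\]
Put $F(m)=f(m)+Kd\eta m$ and
\[
\gamma=\max_{-1\le m\le-\eta}F(m)-\min_{-1\le m\le1}F(m).
\]
Then $\gamma>0$ and, in probability as $n\to\infty$,
\begin{itemize}
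\item[(a)] $\frac1n\log E_\boxminus(\tau_\boxplus)\to\gamma$ and $\frac1n\log t_{\rm mix}\to\gamma$;
\item[(b)] $P_\boxminus\big(\tau_\boxplus>xE_\boxminus(\tau_\boxplus)\big)\to e^{-x}$ for all $x\ge0$.
\end{itemize}
\end{theorem}

The third theorem identifies the profile at zero magnetisation.

\begin{theorem}\label{t:ZB}
There is a universal $c>0$ such that, if $d\theta^3\le c$, then the following limits exist and are equal,
for every $t\in[-1,1]$:
\[
\lim_{n\to\infty}f_{n,t}(0)=\lim_{n\to\infty}\phi_{n,-1}=\lim_{n\to\infty}\phi_{n,0}=:\phi_{\rm SG}.
\]
\end{theorem}

\begin{corollary}\label{c:zero}
In Theorem~\ref{t:cross} with $h=0$,
\[
\gamma=\phi_{\rm F}-\phi_{\rm SG}.
\]
This equals the annealed barrier $\phi_{\rm F}-\log2-\frac d2\log\cosh K$ when $(d-1)\theta^2\le1$, and is
strictly larger when $(d-1)\theta^2>1$.
\end{corollary}

The probability that $G_n$ is simple stays bounded away from zero, so the results also hold for the
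uniform simple $d$-regular graph.

\subsection{Discussion}\label{s:disc}

\noindent{\bf 1.}
The closest earlier work is by Gheissari, Perkins and Yap \cite{GPY}. For every $d\ge3$ and
$(d-1)\theta^2<1$ they show that $f_{n,1}$ converges to the annealed profile. Montanari and Ren \cite{MR}
treat zero magnetisation on locally tree-like near-Ramanujan graphs for $K<1/(4\sqrt{d-1})$. In \cite{CHK}
the profile is constructed along a subsequence. The barrier given by the homogeneous Bethe solution is
compared with simulations in \cite{CRZ}. To our knowledge, the exponent of the crossover time had not been
determined at any temperature beyond reconstruction. Corollary~\ref{c:zero} shows that the homogeneous
Bethe value is wrong there, and that the exponent is non-analytic at the threshold.

\medskip\noindent{\bf 2.}
Zdeborov\'a and Boettcher \cite{ZB} conjectured that the minimum bisection and the maximum cut of $G_n$ add
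up to $|E|+o(n)$. Dembo, Montanari and Sen \cite{DMS} proved this up to $o(\sqrt d)n$ as $d\to\infty$. The
positive-temperature version, proved in \cite{GPY} up to reconstruction, says that the expected fractions of
cut edges in the antiferromagnet and in the zero-magnetisation ferromagnet add up to $1+o(1)$. Since free
energies are convex in $K$, Theorem~\ref{t:ZB} gives this identity for all but countably many $K$ with
$d\theta^3<c$. That range exceeds the reconstruction threshold by a factor of order $d^{1/6}$.

\medskip\noindent{\bf 3.}
We use the interpolation method of Guerra and Toninelli \cite{GT}, in its versions for diluted models and
prescribed degrees \cite{FL,BGT,Sa,Hu}. For a ferromagnet it produces a series $\sum_k(-\theta)^kD_k^2/k$,
where $D_k$ measures the difference between two overlaps of $k$ replicas. The odd terms have the wrong
sign, and fixing the magnetisation deals only with the first of them. We show that every $D_k$ is bounded
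in terms of $D_2$, so that the second term dominates the series. The argument is a cavity contraction in the
style of Talagrand \cite{Ta}. It differs from the high-temperature arguments in that it never controls
$D_2$ itself, and so needs no information about replica symmetry breaking.

For the dynamics we use potential theory \cite{BdH} and a Hubbard--Stratonovich transformation, following
\cite{BB,KLR}. This writes $\mu$ as a mixture of random-field Curie--Weiss models, for which capacities can
be bounded with random paths, as in \cite{BBI}.

\medskip\noindent{\bf 4.}
We treat only constant degree, and Theorem~\ref{t:cross} needs $d$ large. For $h>0$ we have no formula for
$f$ beyond reconstruction. The bound on $K$ in Theorem~\ref{t:cross} is what makes the Curie--Weiss profiles
convex near the saddle (Lemma~\ref{l:convex}). We do not reach zero temperature, and so we do not settle the
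conjecture of \cite{DHJN} that the energy barrier $\Gamma_n^\star$ divided by $n$ converges. Appendix~A
contains an elementary complement for that regime: $\Gamma_n^\star/n$ is determined up to $o(\sqrt d)$ by the
Parisi constant.

\medskip\noindent{\bf Outline.}
Section~\ref{s:aux} constructs a randomised Configuration Model and derives its cavity equations.
Section~\ref{s:contr} proves the contraction estimate. Theorems~\ref{t:profile} and~\ref{t:ZB} are proved in
Section~\ref{s:proofs}, and Theorem~\ref{t:cross} and Corollary~\ref{c:zero} in Section~\ref{s:dyn}.

\section{A randomised Configuration Model}\label{s:aux}

In Sections~\ref{s:aux}--\ref{s:proofs} we fix $\epsilon\in(0,\frac14]$. The letter $C$ denotes universal
constants. Constants in $O(\cdot)$ may depend on $d,K,\epsilon$, but on nothing else.

\subsection{Regularity and concentration}\label{s:reg}

Consider a signed multigraph on $n$ vertices with degrees at most $d$. A uniform configuration with $k+1$
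up-spins arises from a uniform one with $k$ up-spins by one flip. Hence $\log[Z(m)/\binom nk]$, as a function
of the number $k$ of up-spins, has increments at most $2Kd$ in absolute value. So the $f_{n,t}$ are
asymptotically equicontinuous on $[-1,1]$. By concavity of the entropy, for $\xi\in I_\epsilon$ and
$m\in[-1,1]$,
\begin{equation}\label{lip}
\log Z(m)\le\log Z(\xi)+\big(Kd+\artanh(1-\epsilon)\big)\,n|m-\xi|+O(\log n).
\end{equation}
The same holds block by block if the magnetisation is prescribed in each of two blocks of vertices.

Adding an edge changes any of our log-partition functions by at most $K$. Switching two edges or changing a
sign changes it by at most $4K$. By the Azuma--Hoeffding inequality, its deviations from the mean are
sub-Gaussian on scale $\sqrt n$. This also applies to the uniform partial matchings below, which can be
generated by permuting the half-edges within each block.

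\subsection{Construction}

Put
\[
L=\lfloor n^{1/8}\rfloor,\qquad W=Kd+\artanh(1-\tfrac14\epsilon)+1,\qquad \varphi(x)=W\sqrt{x^2+L^{-2}}.
\]
Then $\varphi(x)\ge W|x|$, $|\varphi'|\le W$ and $0\le\varphi''\le WL$. Vertices are divided into
\emph{blocks} $a$ and edges into \emph{classes} $c$, in one of two ways.
\begin{itemize}
\item[(I)] There is one block, $a=1$. The classes $+$ and $-$ are the signs of the edges.
\item[(II)] There are two blocks and all signs are $+$. The classes $11,12,22$ give the blocks of the endpoints.
\end{itemize}
A \emph{design} $\cD$ consists of integers $\bar n_a\in[n/3,n]$ and $\bar e_c\ge0$, and numbers
$\bar\xi_a\in I_\epsilon$. We require that $\bar e_c$ edges of each class $c$ leave between $n^{3/4}$ and
$3n^{3/4}$ of the $d\bar n_a$ half-edges of each block unmatched. Given a design and parameters
$\xi_a\in[\bar\xi_a,\bar\xi_a+1/L]$, we build a spin system in three steps.

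\smallskip\noindent\emph{The graph.}
Add to each $\bar n_a$ and each $\bar e_c$ an independent uniform element of $\{0,\dots,L-1\}$. Take a uniform
signed partial matching with these numbers of vertices and edges, each vertex having $d$ half-edges. An edge
contributes $Kj_{uv}\sigma_u\sigma_v$ to the exponent of the Gibbs weight. Unmatched half-edges are called
\emph{free}.

\smallskip\noindent\emph{The penalty.}
Let $m_a(\sigma)$ be the total spin of block $a$ divided by $\bar n_a$. Add
$-\sum_a\bar n_a\varphi(m_a-\xi_a)$ to the exponent, and put $w_a(\sigma)=-\varphi'(m_a-\xi_a)$.

\smallskip\noindent\emph{The test vertices.}
Let $\pi_a$ be the law of the function $\sigma\mapsto\sigma_v$, where $v$ is the vertex of a uniform free
half-edge of block $a$. In case (I) we \emph{define} the objects with index $2$ by reflection: $\pi_2$ is the
law of $-\zeta$ for $\zeta\sim\pi_1$, and $\xi_2=-\xi_1$, $w_2=-w_1$. In both cases put
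$\rho_a=\alpha_a\pi_1+(1-\alpha_a)\pi_2$, where
\[
\text{(I)}\ \ \alpha_1=1-\alpha_2=\frac{\bar e_+}{\bar e_++\bar e_-},\qquad
\text{(II)}\ \ \alpha_1=\frac{2\bar e_{11}}{2\bar e_{11}+\bar e_{12}},\quad
\alpha_2=\frac{\bar e_{12}}{2\bar e_{22}+\bar e_{12}}.
\]
So $\rho_a$ describes the signed spin at the far end of a typical edge, and
\begin{equation}\label{rho}
\rho_2-\rho_1=(\alpha_1-\alpha_2)(\pi_2-\pi_1),\qquad|\alpha_1-\alpha_2|\le1.
\end{equation}
A \emph{test vertex of type} $(\ell,x,w)$, with $\ell\le d$, $x\in[0,1]$ and $|w|\le W$, carries a new spin $s$
and contributes
\[
s\Big(w+K\sum_{i=1}^\ell\zeta_i(\sigma)\Big),\qquad \zeta_1,\dots,\zeta_\ell\ \text{ i.i.d.\ with law }
(1-x)\rho_1+x\rho_2.
\]
It belongs to no block and uses up no half-edges. For each type with $x,w\in L^{-1}\mathbb Z$ we add an
independent number of test vertices, uniform on $\{0,\dots,L-1\}$. There are $O(L^3)$ of them in total.

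\smallskip
Let $Z_{\rm aux}$ be the resulting partition function and $\Phi(\cD)=\EE\log Z_{\rm aux}$. We write $\la\cdot\ra$
for the Gibbs average over independent replicas $\sigma^1,\sigma^2,\dots$, and $\la\cdot\ra_{\ell,x,w}$ for the
average after one more test vertex of type $(\ell,x,w)$, with spin $s$, has been added. Put
\[
\bar w_a=\EE\la w_a\ra,\qquad \err=L^{-1}+\sum_a\EE\big\la|w_a-\bar w_a|\big\ra.
\]
Let $Z_{\rm hard}$ be the partition function of the graph alone, with the magnetisation of block $a$ fixed at
$\bar\xi_a$.

\begin{lemma}\label{l:pen}
{\rm(a)} For every realisation, $\log Z_{\rm aux}=\log Z_{\rm hard}+O(n/L)$ and $\la|m_a-\xi_a|\ra=O(1/L)$.

{\rm(b)} For every design, the average of $\err$ over $\xi_a\in[\bar\xi_a,\bar\xi_a+1/L]$ is $O(1/L)$.
\end{lemma}

\begin{proof}
(a) The test vertices change the log-weight of a configuration by $O(L^3)$. The penalty at magnetisation
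$\bar\xi_a$ is $O(n/L)$. By \eqref{lip} and the choice of $W$, the configurations with given values of the $m_a$
have total weight at most $Z_{\rm hard}\exp(-\sum_a\bar n_a|m_a-\xi_a|+O(n/L))$. Both claims follow.

(b) Regard $Y=\bar n_a^{-1}\log Z_{\rm aux}$ as a function of $\xi_a$. Then
\[
Y'=-\la w_a\ra\in[-W,W],\qquad Y''\ge\bar n_a\big\la(w_a-\la w_a\ra)^2\big\ra-WL.
\]
Integrating over the window shows that the average of $\la(w_a-\la w_a\ra)^2\ra$ is $O(L/n)$.

Next, $\tilde Y=Y+\frac12WL\xi_a^2$ is convex, and $\tilde Y'$ increases by $O(1)$ on any interval of length
$3/L$. Also $\EE|Y-\EE Y|=O(n^{-1/2})$, by Section~\ref{s:reg} and because the random counts and the test
vertices affect $\log Z_{\rm aux}$ by $O(L^3)$. Comparing derivatives with difference quotients of step $L^{-2}$
gives
\[
\EE|Y'-\EE Y'|\le\EE\tilde Y'(\xi_a+L^{-2})-\EE\tilde Y'(\xi_a-L^{-2})+O(L^2n^{-1/2}).
\]
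The average of the right side over the window is $O(1/L)$.
\end{proof}

\subsection{Cavity equations}

For a law $\pi$ on functions of $\sigma$ and a finite set $B$ of replica indices, let
$Q_B^\pi=\int\prod_{l\in B}\zeta(\sigma^l)\,\pi(d\zeta)$, and $Q_k^\pi=Q^\pi_{\{1,\dots,k\}}$. Define
\[
\Delta_k=Q_k^{\pi_2}-Q_k^{\pi_1},\qquad D_k=\big(\EE\la\Delta_k^2\ra\big)^{1/2}\le2.
\]
In case (I), $D_k=0$ for even $k$.

\begin{lemma}\label{l:cav}
For all $k\ge1$, all types $(\ell,x,w)$ and $a=1,2$,
\begin{align}
\EE\la\Delta_k^2\ra_{\ell,x,w}&=D_k^2+O(k/L),\label{stat}\\
\EE\la\Delta_kQ_k^{\pi_a}\ra&=\EE\la\Delta_k\,s^1\cdots s^k\ra_{d-1,\,a-1,\,\bar w_a}+O(k\err),\label{C1}\\
\xi_a&=\EE\la s\ra_{d,\,a-1,\,\bar w_a}+O(\err),\label{C2}\\
\xi_a\,\EE\la\Delta_1\ra&=\EE\iint\frac{\la\Delta_1(\zeta+\theta\zeta')\ra}{1+\theta\la\zeta\zeta'\ra}\,
\pi_a(d\zeta)\rho_a(d\zeta')+O(\err).\label{C3}
\end{align}
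\end{lemma}

\begin{proof}
A bounded shift of the uniform counts changes their law by $O(1/L)$ in total variation. This gives
\eqref{stat} for $x,w\in L^{-1}\mathbb Z$. Rounding $x$ changes the law of the $\zeta_i$ by $O(1/L)$, and
rounding $w$ changes a bounded $k$-replica average by $O(k/L)$. So \eqref{stat} holds for all types.

In case (I), the remaining equations for $a=2$ are the reflections of those for $a=1$. So let $a$ be an actual
block. The left side of \eqref{C1} is $\EE\la\Delta_k\sigma_v^1\cdots\sigma_v^k\ra$, where $v$ is the vertex of a
uniform free half-edge of block $a$. Up to an error $O(n^{-1/4})$ in total variation, the other $d-1$ half-edges
at $v$ are matched to other vertices, and the classes of these edges are i.i.d., independent of the counts, with
the proportions that define $\rho_a$.

Condition on the counts and on these classes, and delete $v$. What remains is a uniform partial matching whose
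counts are shifted by at most $d$. The former partners of $v$ are distinct uniform free half-edges of the
appropriate blocks. At a cost $O(1/L)$ we undo the shift and sample the partners with replacement. The deletion
changes the set of free half-edges by $O(1)$ elements. Hence it changes $\Delta_k$ by $O(n^{-3/4})$, and the test
vertices before and after it can be coupled outside an event of probability $O(L^3n^{-3/4})$.

By Taylor's formula, $\sigma_v$ enters the penalty through the term $\sigma_vw_a(\sigma)+O(L/n)$. Interpolate
linearly between $w_a(\sigma)$ and $\bar w_a$. On the other spins, each interpolating Gibbs measure has density at
most $e^{2(W+Kd)}$ with respect to the measure without $v$. So this replacement costs
$O(k\,\EE\la|w_a-\bar w_a|\ra)$. Now $v$ is a test vertex of type $(d-1,a-1,\bar w_a)$, which proves \eqref{C1}.

For \eqref{C2}, apply the same argument to a uniform vertex of block $a$, and use Lemma~\ref{l:pen}(a) to identify
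its mean spin. For \eqref{C3}, choose a uniform half-edge of block $a$, at the vertex $v$ say. By
Lemma~\ref{l:pen}(a), the left side is $\EE\la\Delta_1\sigma_v\ra+O(1/L)$. The half-edge is matched with
probability $1-O(n^{-1/4})$. Delete only its edge. As above, up to an error $O(1/L)$, we obtain the auxiliary
system together with independent $\zeta\sim\pi_a$ and $\zeta'\sim\rho_a$. Restoring the edge reweights the Gibbs
measure by $1+\theta\zeta\zeta'$.
\end{proof}

\begin{lemma}\label{l:incr}
Let $c$ be the class of edges of sign $j$ between blocks $a$ and $a'$. Increasing $\bar e_c$ by one changes
$\Phi(\cD)$ by
\[
\log\cosh K-\sum_{k\ge1}\frac{(-j\theta)^k}k\,\EE\la Q_k^{\pi_a}Q_k^{\pi_{a'}}\ra+O(1/L).
\]
The same expression, still evaluated in $\cD$, is valid for a second added edge. The lemma also holds for the
system without penalty and test vertices.
\end{lemma}

\begin{proof}
The new graph is obtained by joining two uniform free half-edges. This multiplies the partition function by
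$\cosh K\,(1+j\theta\la\zeta\zeta'\ra)$, where $(\zeta,\zeta')$ has law $\pi_a\otimes\pi_{a'}$ up to an error
$O(n^{-3/4})$. Now expand the logarithm. The expected number of test vertices that have to be resampled is
$O(L^3n^{-3/4})$, and each affects $\log Z_{\rm aux}$ by $O(1)$. After the first addition, the law of the system
has changed by $O(1/L)$ in total variation, which gives the second claim.
\end{proof}

\section{Control of the multi-overlaps}\label{s:contr}

The following estimate is the core of the paper. It holds in both cases (I) and (II).

\begin{proposition}\label{p:contr}
There is a universal $c>0$ such that, if $d\theta^3\le c$, then with $r=|\xi_1-\xi_2|+\sqrt{\err}$,
\[
D_1\le C\theta D_2+O(r),\qquad D_k\le2^k\big(Cd\theta^2D_2+O(r)\big)\quad(k\ge1).
\]
\end{proposition}

\begin{proof}
We may assume that $\theta\le\frac18$. We may also assume that $\err$ is smaller than a constant depending on
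$d,K,\epsilon$, since otherwise the claim follows from $D_k\le2$. By \eqref{stat} there is $A=O(1)$, $A\ge1$, such
that $\hat D_k=D_k+A\sqrt{k\err}$ bounds the $L^2$ norm of $\Delta_k$ under every $\EE\la\cdot\ra_{\ell,x,w}$. By
\eqref{rho}, it also bounds the norm of $Q_B^{\rho_2}-Q_B^{\rho_1}$ for $|B|=k$. Put
\[
N=\sup_{k\ge1}2^{-k}\hat D_k,\qquad \Lambda=d\big(\theta\hat D_1+\theta^2\hat D_2+\theta^3N\big).
\]
Define $c_{k,i}\ge0$ by $\sum_ic_{k,i}z^i=(\frac{1+z}{1-z})^k$. We have $c_{k,1}=2k$, $c_{k,2}=2k^2$ and
$\sum_{i\ge3}c_{k,i}(2\theta)^i\le(8\theta)^3(5/3)^k$. Therefore
\begin{equation}\label{series}
d\sum_{i\ge1}c_{k,i}\,\theta^i\hat D_i\le C2^k\Lambda.
\end{equation}

\smallskip\noindent\emph{Step 1: a path of test vertices.}
We deform a vertex of the first kind into one of the second kind, adjusting its field so that its mean spin moves
linearly. Let
\[
M(x,w)=\EE\la s\ra_{d,x,w},\qquad \chi_\ell(x,w)=\EE\big[1-\la s\ra_{\ell,x,w}^2\big].
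\]
We can write $\la s\ra_{\ell,x,w}=\tanh(w+X)$, where $X$ does not depend on $w$ and changes by at most $K$ when an
edge is attached. Hence
\begin{equation}\label{chi}
\partial_wM=\chi_d\ge\sech^2(W+Kd),\qquad \chi_{d-1}\le e^{2K}\chi_d.
\end{equation}
By \eqref{C2}, the numbers $M(0,\bar w_1)$ and $M(1,\bar w_2)$ lie in $I_{\epsilon/4}$ and differ by $O(r)$. So the
equation
\[
M(x,w(x))=(1-x)M(0,\bar w_1)+xM(1,\bar w_2)
\]
defines a smooth function $w\colon[0,1]\to[-W,W]$ with $w(0)=\bar w_1$ and $w(1)=\bar w_2$.

To bound $\partial_xM$, single out one of the $d$ edges. Write $\la\cdot\ra'=\la\cdot\ra_{d-1,x,w}$ and
$u=\la s\ra'$. Attaching the last edge to $\zeta$ changes the mean of $s$ from $u$ to
\[
u+\theta\,\frac{\la(1-us)\zeta\ra'}{1+\theta\la s\zeta\ra'}
=u+\sum_{i\ge1}(-1)^{i-1}\theta^i\big\la(1-us^1)\,s^2\cdots s^i\,\zeta(\sigma^1)\cdots\zeta(\sigma^i)\big\ra'.
\]
The derivative $\partial_xM$ is $d$ times the expected integral of this expression against
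$(\rho_2-\rho_1)(d\zeta)$. Since $\la(1-us)^2\ra'=1-u^2$, the Cauchy--Schwarz inequality gives
\[
|\partial_xM|\le d\sqrt{\chi_{d-1}}\sum_{i\ge1}\theta^i\hat D_i\le C\Lambda\sqrt{\chi_{d-1}}.
\]
Thus $\chi_d|w'(x)|\le C\Lambda\sqrt{\chi_{d-1}}+O(r)$, and by \eqref{chi},
\begin{equation}\label{wprime}
\sqrt{\chi_{d-1}}\,|w'(x)|\le C\Lambda+O(r).
\end{equation}

\smallskip\noindent\emph{Step 2: the bound on $N$.}
Fix $k$ and let $\Psi(x,w)=\EE\la\Delta_k\,s^1\cdots s^k\ra_{d-1,x,w}$. By \eqref{C1},
\[
D_k^2=\Psi(1,\bar w_2)-\Psi(0,\bar w_1)+O(k\err).
\]
Differentiating in $w$ inserts the factor $\sum_{l\le k}(s^l-u)$, whose second moment is $k\chi_{d-1}$. So
$|\partial_w\Psi|\le\hat D_k\sqrt{k\chi_{d-1}}$. With $\la\cdot\ra''=\la\cdot\ra_{d-2,x,w}$,
\[
\partial_x\Psi=(d-1)\,\EE\int
\frac{\big\la\Delta_k\prod_{l\le k}s^l(1+\theta s^l\zeta(\sigma^l))\big\ra''}{(1+\theta\la s\zeta\ra'')^k}\,
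(\rho_2-\rho_1)(d\zeta).
\]
Expand in powers of $\theta$, using new replicas for the denominator. The term of order zero integrates to zero.
The coefficient of $\theta^i$ is a linear combination, with total absolute weight $c_{k,i}$, of terms
$\EE\la\Delta_k\,U\,(Q_B^{\rho_2}-Q_B^{\rho_1})\ra''$, where $|B|=i$ and $U$ is a product of spins $s^l$. Each of
these is at most $\hat D_k\hat D_i$ in absolute value. By \eqref{series},
$|\partial_x\Psi|\le C2^k\hat D_k\Lambda$.

Integrating along $x\mapsto(x,w(x))$ and using \eqref{wprime}, we find
\[
D_k^2\le2^k\hat D_k\big(C\Lambda+O(r)\big)+O(k\err).
\]
The same bound then holds for $\hat D_k^2$. Dividing by $\hat D_k\ge\sqrt{k\err}$ gives
\begin{equation}\label{Nbound}
N\le C\Lambda+O(r).
\end{equation}

\smallskip\noindent\emph{Step 3: the bound on $D_1$.}
The term $d\theta\hat D_1$ in $\Lambda$ has a large coefficient, and must be controlled through the constraint on
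the magnetisation. With $B_i=\{2,\dots,i+1\}$, the integral in \eqref{C3} equals
\[
\sum_{i\ge0}(-\theta)^i\,\EE\Big\la\Delta_1\big(Q_{i+1}^{\pi_a}Q_{B_i}^{\rho_a}
+\theta\,Q_{i+1}^{\rho_a}Q_{B_i}^{\pi_a}\big)\Big\ra.
\]
Subtract the equation for $a=1$ from that for $a=2$. The term $i=0$ contributes at least $(1-\theta)D_1^2$. A term
with $i\ge1$ contributes at most $2\theta^iD_1(D_i+D_{i+1})$ in absolute value. The left side is at most
$|\xi_1-\xi_2|D_1$. Hence
\[
(1-\theta)D_1^2\le D_1\big(|\xi_1-\xi_2|+C\theta D_1+C\theta D_2+C\theta^2N\big)+O(\err),
\]
and for small $\theta$ we obtain
\begin{equation}\label{D1bound}
\hat D_1\le C\theta D_2+C\theta^2N+O(r).
\end{equation}
Inserting \eqref{D1bound} in \eqref{Nbound} gives $N\le Cd\theta^2D_2+Cd\theta^3N+O(r)$. If $c$ is small, the
middle term can be absorbed in the left side. This is the second claim, and the first follows from
\eqref{D1bound}.
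\end{proof}

\section{Proof of Theorems~\ref{t:profile} and~\ref{t:ZB}}\label{s:proofs}

Conditionally on the number of edges in each class, the signed Configuration Model is uniform. These numbers lie
within $O(\sqrt n)$ of their means in $L^1$, and $\EE\log Z_{\rm hard}$ is $K$-Lipschitz in each of them. So, by
Lemma~\ref{l:pen}(a), if the $\bar e_c$ are within $O(n^{3/4})$ of the mean counts of such a model, then
$\Phi(\cD)$ equals the mean log-partition function of that model, with block magnetisations $\bar\xi_a$, up to
$O(n/L)$. We use this at both ends of each interpolation.

\subsection{Proof of Theorem~\ref{t:profile}}

Note that $d^2\theta^5\le c$ implies $d\theta^3\le\sqrt c$. We use case (II), with $\bar n_1+\bar n_2=n$. Start from
$\bar e_{12}=0$ and $\bar e_{aa}=\lfloor\frac12d\bar n_a-n^{3/4}\rfloor$. In one step, we remove one edge of class
$11$ and one of class $22$, obtaining a design $\cD$, and then add two edges of class $12$. We stop when
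$\bar e_{12}$ is within $2$ of $d\bar n_1\bar n_2/n$.

By Lemma~\ref{l:incr}, a step changes $\Phi$ by $\sum_{k\ge1}(-\theta)^kD_k^2/k+O(1/L)$, with $D_k$ evaluated in
$\cD$. By Proposition~\ref{p:contr},
\[
\sum_{k\ge1}\frac{(-\theta)^k}kD_k^2\ge\tfrac12\theta^2D_2^2-\theta D_1^2-\sum_{k\ge3}\theta^kD_k^2
\ge\theta^2D_2^2\big(\tfrac12-C\theta-Cd^2\theta^5\big)-O(r^2).
\]
The bracket is positive when $c$ is small. Sum over the $O(n)$ steps and average over $\xi_1,\xi_2$, using
Lemma~\ref{l:pen}(b). The initial design corresponds to two independent Configuration Models. The final one
corresponds to a single Configuration Model, where dropping the constraint on the individual blocks only increases
the partition function. Therefore
\begin{equation}\label{super}
nf_{n,1}\Big(\frac{\bar n_1\bar\xi_1+\bar n_2\bar\xi_2}n\Big)\ge
\bar n_1f_{\bar n_1,1}(\bar\xi_1)+\bar n_2f_{\bar n_2,1}(\bar\xi_2)
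-O\big(n(\bar\xi_1-\bar\xi_2)^2+n^{7/8}\big).
\end{equation}

Take $\bar\xi_1=\bar\xi_2=m$. Then $nf_{n,1}(m)$ is superadditive for $\bar n_1/\bar n_2\in[\frac12,2]$, up to an error
$O(n^{7/8})$. Since $\sum_nn^{7/8-2}<\infty$, the theorem of de Bruijn and Erd\H{o}s \cite[Theorem~23]{dBE} shows that
the bounded sequence $f_{n,1}(m)$ converges. This holds for every $m\in(-1,1)$, and equicontinuity gives uniform
convergence on $[-1,1]$. The limit is even by spin-flip symmetry. Taking $\bar n_1=\bar n_2$ in \eqref{super} gives
\eqref{semiconcave}. \qed

\subsection{Proof of Theorem~\ref{t:ZB}}

We use case (I), with $\bar n_1=n$, $\bar\xi_1=0$ and $\bar e_++\bar e_-=\lfloor\frac12dn-n^{3/4}\rfloor$. By
Lemma~\ref{l:incr}, moving one edge from class $-$ to class $+$ changes $\Phi$ by
\begin{equation}\label{sign}
\frac12\sum_{k\text{ odd}}\frac{\theta^k}kD_k^2+O(1/L).
\end{equation}
Here $D_2=0$ and $|\xi_1-\xi_2|\le2/L$, so Proposition~\ref{p:contr} gives $D_k\le2^kO(\sqrt{\err})$. Hence
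\eqref{sign} is $O(\err)$. Summing over the steps and averaging over $\xi_1$, we get
\[
f_{n,t}(0)=f_{n,0}(0)+O(n^{-1/8})\qquad\text{for all }t\in[-1,1].
\]

For $t=0$ the law of the signs is invariant under $j_{uv}\mapsto x_ux_vj_{uv}$ for all $x\in\{-1,+1\}^V$. So the
Gibbs measure, averaged over the signs, is uniform. With high probability, half of the Gibbs weight is then carried
by configurations with $|S|\le n^{2/3}$. By \eqref{lip}, $\phi_{n,0}=f_{n,0}(0)+o(1)$.

Formula \eqref{sign} also holds without penalty and test vertices, and its main term is non-negative. Thus
\[
f_{n,-1}(0)\le\phi_{n,-1}\le\phi_{n,0}+o(1).
\]
So all the sequences in the theorem differ by $o(1)$. Finally, the free energy $\phi_{n,-1}$ of the antiferromagnet
converges, by Bayati, Gamarnik and Tetali \cite{BGT}. \qed

\section{Proof of Theorem~\ref{t:cross} and Corollary~\ref{c:zero}}\label{s:dyn}

\subsection{The energy landscape}

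Let $A$ be the adjacency matrix of $G_n$, with loops counted twice, and let
$A_0=A-\frac dn\mathbf 1\mathbf 1^T$. Let $Z_S$ be the sum of $e^{-\beta\cH(\sigma)}$ over the $\sigma$ with
$S(\sigma)=S$. With high probability,
\begin{equation}\label{good}
\|A_0\|\le3\sqrt d,\qquad \max_S\big|\tfrac1n\log Z_S-F(S/n)\big|=o(1).
\end{equation}
The first statement follows from Friedman's theorem, in the form proved by Bordenave \cite{Bo} for the
Configuration Model. The second follows from Theorem~\ref{t:profile} and concentration. It suffices to prove the
theorem for a deterministic sequence of graphs that satisfies \eqref{good}. Put
\[
\epsilon=\tfrac14(1-\eta_0),\qquad\lambda=Kd,\qquad b=\max\{1,K\sqrt d\},\qquad
q(m)=\tfrac12\lambda m^2+\lambda\eta m.
\]
Given $C_1=C_1(\epsilon)$, the choice $C_0=e^{C_1}$ and $c_0=1/(2C_1)$ ensures that
\begin{equation}\label{window}
\lambda\ge e^{C_1b}.
\end{equation}
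We take $C_1$ so large that Lemma~\ref{l:convex} below holds and $\lambda\epsilon^2\ge12b$. We have
\begin{equation}\label{split}
-\beta\cH(\sigma)=nq(S(\sigma)/n)+\tfrac12K\sigma^TA_0\sigma,\qquad
\big|\tfrac12K\sigma^TA_0\sigma\big|\le\tfrac32bn,
\end{equation}
and so $|F-q|\le3b$. Let $m_*$ minimise $F$. Since $f$ is even, we can take $m_*\le0$. The minimum of $q$ is at
$-\eta$, so
\begin{equation}\label{mstar}
q(m_*)-q(-\eta)\le6b,\qquad|m_*+\eta|\le\epsilon.
\end{equation}
If $m\notin I_\epsilon$ and $|m'+\eta|\le\epsilon$, then $|m+\eta|\ge3\epsilon$, and therefore
\begin{equation}\label{outside}
q(m)-q(m')\ge4\lambda\epsilon^2\ge48b.
\end{equation}
In particular $F(-1)\ge F(m')+42b$ for all such $m'$. It follows that
\begin{equation}\label{gamma}
\gamma=\max_{m\le m_*}F(m)-F(m_*)\ge42b.
\end{equation}
Let $S_*$ be the largest possible value of $S$ that does not exceed $nm_*$, and let $\mu_*=Z_{S_*}/Z$.

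\subsection{A mixture of Curie--Weiss models}

The matrix $\Sigma=K(A_0+3\sqrt d\,\mathrm{Id})$ is positive semi-definite, with norm at most $6b$. Let $y$ be a
centred Gaussian vector with covariance $\Sigma$, and write $\mathbf E$ for its expectation. Put
\[
a_S(y)=\sum_{S(\sigma)=S}e^{y\cdot\sigma},\qquad
\nu_S^y(\sigma)=\frac{e^{y\cdot\sigma}}{a_S(y)},\qquad
z_S(y)=e^{-\frac32K\sqrt d\,n+nq(S/n)}a_S(y).
\]
By \eqref{split},
\begin{equation}\label{HS}
\mathbf E\big[z_S(y)\nu_S^y(\sigma)\big]=e^{-\beta\cH(\sigma)}\quad\text{if }S(\sigma)=S,\qquad
\mathbf E\,z_S(y)=Z_S.
\end{equation}
Call $y$ \emph{good} if $|y|\le13b\sqrt n$. Let $\mathbf P_S$ be the law of $y$ reweighted by $z_S(y)/Z_S$. It is a
mixture of Gaussians with mean $\Sigma\sigma$ and covariance $\Sigma$. So $|y|^2$ has mean at most $42b^2n$ under
$\mathbf P_S$, and
\begin{equation}\label{mostgood}
\mathbf P_S(y\text{ is good})\ge\tfrac34.
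\end{equation}

\begin{lemma}\label{l:convex}
For every good $y$ there is a convex function $g_y$ on $I_\epsilon$ such that
\[
|\log z_S(y)-ng_y(S/n)|\le\log(n+1)\qquad\text{for }S/n\in I_\epsilon.
\]
For $S/n\notin I_\epsilon$ and large $n$, we have $z_S(y)\ge z_{S_*}(y)$.
\end{lemma}

\begin{proof}
Let $\psi(m)=\min_u[\frac1n\sum_v\log2\cosh(y_v+u)-um]$. The minimiser $u=u(m)$ solves
$\frac1n\sum_v\tanh(y_v+u)=m$. For $m=S/n$, the ratio $a_S(y)e^{-n\psi(m)}$ is the probability that independent spins
in the fields $y_v+u$ have total spin $S$, which is their mean. An integer mean of a sum of independent Bernoulli
variables is a mode \cite{Da}, so this probability is at least $1/(n+1)$. We take $g_y=q+\psi-\frac32K\sqrt d$.

At most $\epsilon n/4$ of the $|y_v|$ exceed $B=26b/\sqrt\epsilon$. For $m\in I_\epsilon$ this forces
$|u|\le B+\artanh(1-\epsilon/4)$. Hence, for $C_1(\epsilon)$ large,
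\[
-\frac1{\psi''(m)}=\frac1n\sum_v\sech^2(y_v+u)\ge\tfrac12\sech^2\big(2B+\artanh(1-\tfrac14\epsilon)\big)
\ge e^{-C_1b}.
\]
By \eqref{window}, $g_y''=\lambda+\psi''\ge0$. The last claim follows from \eqref{outside}, because
$|\log a_S(y)|\le14bn$ for all $S$.
\end{proof}

\subsection{The capacity}

The Dirichlet form of the dynamics is
\[
\cE(g)=\sum_{\{\sigma,\sigma'\}:\,\sigma\sim\sigma'}\min\{\mu(\sigma),\mu(\sigma')\}\,(g(\sigma)-g(\sigma'))^2,
\]
and $\capa(X,Y)$ is the minimum of $\cE(g)$ over the $g$ with $g=1$ on $X$ and $g=0$ on $Y$. Let
$U=\{\sigma\colon S(\sigma)\le S_*\}$. Testing with the indicator of $U$ gives
\begin{equation}\label{capup}
\capa(\sigma,\sigma')\le\cE(1_U)\le n\mu_*\qquad(\sigma\in U,\ \sigma'\notin U).
\end{equation}

\begin{proposition}\label{p:cap}
$\capa(\boxminus,\boxplus)=e^{o(n)}\mu_*$.
\end{proposition}

\begin{proof}
Only the lower bound remains. The measure $\nu_S^y$ is the law of independent spins conditioned on their sum. By
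Efron's theorem \cite{Ef}, it is stochastically increasing in $S$. Coupling consecutive measures monotonically gives
a random path of $n$ single flips from $\boxminus$ to $\boxplus$, whose configuration of total spin $S$ has law
$\nu_S^y$. If $g(\boxminus)=1$ and $g(\boxplus)=0$, then the Cauchy--Schwarz inequality along this path yields
\[
1\le n\sum_S\ \sum_{S(\sigma)=S}\nu_S^y(\sigma)\sum_{\sigma'\sim\sigma}(g(\sigma)-g(\sigma'))^2.
\]
Multiply by $\min_Sz_S(y)$, take the expectation, and use \eqref{HS}. One flip changes $\beta\cH$ by at most
$4\lambda$, so
\begin{equation}\label{flow}
\mathbf E\min_Sz_S(y)\le2ne^{4\lambda}Z\capa(\boxminus,\boxplus).
\end{equation}

It remains to show that, for typical $y$, the minimum is nearly attained at $S_*$. Fix $0<\delta<\epsilon$ and let
$S_\pm=S_*\pm2\lfloor\delta n/2\rfloor$. Since $m_*$ minimises $F$, inequality \eqref{semiconcave} gives
$F(m_*\pm\delta)\le F(m_*)+C_*\delta^2$. Under $\mathbf P_{S_*}$, the ratio $z_{S_\pm}/z_{S_*}$ therefore has mean
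\[
Z_{S_\pm}/Z_{S_*}\le e^{C_*\delta^2n+o(n)}.
\]
By Markov's inequality and \eqref{mostgood}, with $\mathbf P_{S_*}$-probability at least $\frac12$, the vector $y$ is
good and both ratios are at most $8e^{C_*\delta^2n+o(n)}$. For such $y$, convexity of $g_y$ gives
\[
g_y(m)\ge g_y(S_*/n)-2C_*\delta-o(1)\qquad(m\in I_\epsilon).
\]
Together with the last part of Lemma~\ref{l:convex}, this shows that
\[
\mathbf E\min_Sz_S(y)\ge\tfrac12Z_{S_*}e^{-2C_*\delta n-o(n)}.
\]
Insert this in \eqref{flow} and let $\delta\downarrow0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:cross}(a)}

For $\sigma\notin Y$, let $h_{\sigma,Y}(\omega)$ be the probability that the dynamics started from $\omega$ reaches
$\sigma$ before $Y$. It equals $1$ at $\sigma$ and $0$ on $Y$. We use two standard facts
\cite[Chapters~7--8]{BdH}:
\begin{equation}\label{pot}
E_\sigma(\tau_Y)=\frac{\sum_\omega\mu(\omega)h_{\sigma,Y}(\omega)}{\capa(\sigma,Y)},\qquad
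h_{\sigma,Y}(\omega)\le\frac{\capa(\omega,\sigma)}{\capa(\omega,Y)}\quad(\omega\notin Y\cup\{\sigma\}).
\end{equation}
Let $\cM=\{\boxminus,\boxplus\}$. From $\omega\notin\cM$, follow a monotone path to $\boxminus$ if $\omega\in U$, and to
$\boxplus$ otherwise. By \eqref{split} and \eqref{mstar}, the measure $\mu$ stays above $\mu(\omega)e^{-10bn}$ along
this path. Hence
\begin{equation}\label{path}
\capa(\omega,\text{endpoint of the path})\ge n^{-1}e^{-10bn}\mu(\omega).
\end{equation}
Write $\mathsf h=h_{\boxminus,\boxplus}$, so that $1-\mathsf h=h_{\boxplus,\boxminus}$. By \eqref{capup}, \eqref{pot} and
\eqref{path},
\[
\mu(\omega)\,|\mathsf h(\omega)-1_U(\omega)|\le n^2e^{10bn}\mu_*\qquad\text{for all }\omega.
\]
By \eqref{good} and \eqref{gamma}, $\mu(U)=e^{\gamma n+o(n)}\mu_*$ with $\gamma\ge42b$. Summing over the $2^n$
configurations, we get $\sum_\omega\mu(\omega)\mathsf h(\omega)=(1+o(1))\mu(U)$. Proposition~\ref{p:cap} now gives
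\[
T:=E_\boxminus(\tau_\boxplus)=(1+o(1))\frac{\mu(U)}{\capa(\boxminus,\boxplus)}=e^{\gamma n+o(n)}.
\]

The dynamics is attractive. In the monotone coupling, all copies have coalesced once the copy started from
$\boxminus$ has reached $\boxplus$. So $t_{\rm mix}\le4T$. Conversely, $\mu(U^c)\ge\frac13$, because $h\ge0$, $S_*\le0$
and $\mu_*\to0$. The mixing time is at least a constant times the relaxation time, and the latter is at least
$\mu(U)\mu(U^c)/\cE(1_U)\ge e^{\gamma n-o(n)}$. \qed

\subsection{Proof of Theorem~\ref{t:cross}(b)}

Apply \eqref{pot} with $Y=\cM$, using \eqref{path} and $\capa(\omega,\sigma)\le n\mu(\sigma)$. For large $n$ this gives
\[
\max_{\sigma\notin\cM}E_\sigma(\tau_\cM)\le n^32^ne^{20bn}\le e^{21bn}.
\]
Let $R=e^{22bn}=o(T)$ and $p(t)=P_\boxminus(\tau_\boxplus>t)$. By monotonicity, $p(t+t')\le p(t)p(t')$. With probability
$1-o(1)$, uniformly in $t$, the dynamics visits $\cM$ during $[t,t+R]$. The strong Markov property at the first such
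visit gives
\[
p(t+t')\ge\big(p(t+R)-o(1)\big)\,p(t').
\]
So every subsequential limit $\bar p$ of $x\mapsto p(xT)$ satisfies $\bar p(x+x')=\bar p(x)\bar p(x')$ at continuity
points. Submultiplicativity and $p(2T)\le\frac12$ give uniform integrability, so $\int_0^\infty\bar p=1$. Hence
$\bar p(x)=e^{-x}$. \qed

\subsection{Proof of Corollary~\ref{c:zero}}

Let $h=0$, so that $F=f$, and take $n$ even. By \eqref{mostgood}, Lemma~\ref{l:convex} and the Cauchy--Schwarz
inequality,
\[
Z_0\le\tfrac43\,\mathbf E[z_0;\,y\text{ good}]\le\tfrac43(n+1)^2\,\mathbf E\sqrt{z_{S_*}z_{-S_*}}
\le\tfrac43(n+1)^2Z_{S_*}.
\]
So $\min f=f(0)$, which is $\phi_{\rm SG}$ by Theorem~\ref{t:ZB}. Since $f$ is even,
$\max_{m\le0}f(m)=\max f=\phi_{\rm F}$. This proves the formula for $\gamma$.

Coja-Oghlan, Loick, Mezei and Sorkin \cite[Theorem~1.1]{CLMS} proved that $\lim\phi_{n,-1}$ equals
$\log2+\frac d2\log\cosh K$ if $(d-1)\theta^2<1$, and is strictly smaller if $(d-1)\theta^2>1$. The boundary case
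follows by continuity, and Theorem~\ref{t:ZB} completes the proof. \qed

\section*{Appendix A: the barrier at zero temperature}

Let $\Gamma_n^\star$ be the energy barrier of \cite{DHJN}, that is, the minimum over paths from $\boxminus$ to
$\boxplus$ of the maximum of $\cH-\cH(\boxminus)$. Let $n$ be even, and let $B_n$ be the size of a minimum bisection.
We claim that, for all $d\ge3$ and $h\ge0$, with high probability,
\[
0\le\Gamma_n^\star-\big(JB_n-\tfrac12hn\big)\le\Big(5J+\frac{h^2}{Jd}\Big)n.
\]
By \cite{DMS}, $B_n/n=\frac14d-\frac12P_*\sqrt d+o(\sqrt d)$ with high probability, where $P_*\approx0.7632$ is the
Parisi constant and the error term refers to $d\to\infty$. For fixed $J$ and $h$, the claim therefore gives
\[
\Gamma_n^\star/n=\tfrac14Jd-\tfrac12JP_*\sqrt d+o(\sqrt d).
\]
The bounds in \cite{D} have an error of order $\sqrt d$.

To prove the claim, note that $\cH-\cH(\boxminus)$ is $J$ times the cut minus $h$ times the number of up-spins. Every
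path passes through a bisection, which gives the lower bound. For the upper bound, write $B_n=\frac14dn-\Delta$, where
$|\Delta|\le\frac34\sqrt d\,n$ by the spectral bound in \eqref{good}. Flip the vertices on one side of an optimal
bisection at i.i.d.\ uniform times, and then do the same on the other side. When each vertex of the first side is still
down with probability $x$, the expected cut is at most
\[
(1-x)B_n+x(1-x)\big(\tfrac12dn-B_n\big)\le B_n+2|\Delta|x-\tfrac14dnx^2.
\]
So the expected energy exceeds $JB_n-\frac12hn$ by at most
\[
\max_x\Big[\big(\tfrac32J\sqrt d+\tfrac12h\big)x-\tfrac14Jdx^2\Big]n\le\Big(\frac92J+\frac{h^2}{2Jd}\Big)n.
\]
The second half of the path is symmetric, except that the field now lowers the energy. By bounded differences, the
energy stays within $o(n)$ of its expectation along the whole path, with high probability. This proves the claim.

\end{document}
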